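# Kronecker positivity for tensor squares of self-conjugate partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\varepsilon>0$ and all large $N$, the tensor square of the irreducible $\mathfrak S_N$-representation of any self-conjugate type $\mu$ with $\mu_1\le N^{3/4-\varepsilon}$ contains every irreducible representation, unless $\mu$ is a square. The exponent $3/4$ is optimal. For a square, the missing types are the six exceptional shapes of Ikenmeyer and Panova and their transposes. In large degree this proves the chopped square and caret conjectures of Pak, Panova and Vallejo and a conjecture of Bessenrodt and Panova. As an application, vanishing rectangular Kronecker coefficients cannot prove superlinear lower bounds on the determinantal complexity of the permanent.

**MSC2020:** 20C30, 05E10, 68Q17

**Keywords:** Kronecker coefficients, tensor squares, positivity, geometric complexity theory

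## 1 Tensor squares and Kronecker positivity

For partitions $\lambda,\mu,\nu$ of $N$, the *Kronecker coefficient* $g(\lambda,\mu,\nu)$ is the multiplicity of the irreducible $\mathfrak S_N$-representation $[\lambda]$ in $[\mu]\otimes[\nu]$. Geometric complexity theory and the character theory of $\mathfrak S_N$ both lead to the question of which $\lambda$ satisfy $g(\lambda,\mu,\mu)>0$.

In complexity theory $\mu$ is a rectangle. Write $a\times b$ for the rectangle with $a$ rows and $b$ columns, and $\bar\lambda$ for $\lambda$ without its first row. Ikenmeyer and Panova [IP17] showed that for a large rectangle and a partition $\lambda$ with few rows and a long first row, the coefficient vanishes only if $\bar\lambda$ lies in
$$\mathscr X:=\{(1),\ (1^2),\ (1^4),\ (1^6),\ (2,1),\ (3,1)\}.$$

In character theory one looks for *universal* $\mu$, meaning that $g(\lambda,\mu,\mu)>0$ for all $\lambda$. Such a $\mu$ equals its transpose $\mu^t$. Saxl conjectured that staircases are universal, and the tensor square conjecture asks for a universal partition of each $N\ne2,4,9$. Both were recently proved [Ope26a, Ope26b]. Those results provide particular shapes and leave open which shapes are universal. We show that all self-conjugate shapes are, except for squares and shapes with a very long first row.

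### 1.1 The main theorem

Let $\ell(\lambda)$ be the number of rows of $\lambda$ and let $\|\lambda\|:=\max(\lambda_1,\ell(\lambda))$. Let $D(\lambda)$ be the side of the Durfee square. We call $\lambda$ *exceptional* if $\bar\lambda\in\mathscr X$ or $\overline{\lambda^t}\in\mathscr X$.

**1.1 Theorem** (Main Theorem). *For every $\varepsilon>0$ there is an $N_0$ with the following property. Let $N\ge N_0$ and let $\mu\vdash N$ be self-conjugate with $\mu_1\le N^{3/4-\varepsilon}$. Then for every $\lambda\vdash N$,*
$$g(\lambda,\mu,\mu)=0\iff \mu\text{ is a square and }\lambda\text{ is exceptional.}$$

**1.2 Remark.** The exponent cannot be improved. By [BR87], $g(\lambda,\mu,\mu)>0$ implies $D(\lambda)\le 2D(\mu)^2$. For large $N$ choose $D\equiv N\pmod 2$ just below $N^{1/4}/2$. Take a self-conjugate $\mu\vdash N$ with $D$ principal hooks of nearly equal lengths. Then $\mu_1\le 2N^{3/4}$, and every $\lambda$ with $D(\lambda)=\lfloor\sqrt N\rfloor$ is missing from the tensor square.

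We say that $\alpha$ *hosts* $\lambda$ if $g(\lambda,\alpha,\alpha)>0$. Sums of partitions are taken rowwise, so a partition is the sum of its columns. We use the following facts.

* *Transposition.* $\alpha$ and $\alpha^t$ host the same partitions. If $\alpha=\alpha^t$ hosts $\lambda$, then it hosts $\lambda^t$. Every $\alpha$ hosts the single row.
* *Cutting.* Split the columns of $\alpha$, or its rows, into two diagrams. If these host $\lambda$ and $\lambda'$, then $\alpha$ hosts $\lambda+\lambda'$. This follows from the semigroup property [CHM07] and transposition.
* *Squares.* $k\times k$ hosts itself [BB04].
* *Rectangles* [IP17, §4]. Let $\bar\lambda\notin\mathscr X$ and $\ell=\max(\ell(\lambda),9)$. If $a>3\ell^{3/2}$, $b\ge3\ell^2$ and $|\bar\lambda|\le ab/6$, then $a\times b$ hosts $\lambda\vdash ab$.
* *Exceptions* [IP17, §§1, 2, 5]. If $\bar\lambda\in\mathscr X$, then no rectangle hosts $\lambda$, and $\lambda$ occurs in no plethysm $\mathrm{Sym}^d(\mathrm{Sym}^nV)$.

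Cutting alone cannot prove Theorem 1.1, because some triples admit no useful cut (see [Zha23]). The following auxiliary result, proved in Section 2, provides the building blocks.

**1.3 Theorem** (Narrow triples). *For every $\varepsilon>0$ and all large $N$, if $\lambda^1,\lambda^2,\lambda^3\vdash N$ satisfy $\|\lambda^1\|\|\lambda^2\|\|\lambda^3\|\le N^{2-\varepsilon}$, then $g(\lambda^1,\lambda^2,\lambda^3)>0$.*

Fix $0<\varepsilon\le1/100$. Call $\mu\vdash N$ *admissible* if $\mu=\mu^t$ and $\mu_1\le N^{3/4-\varepsilon}$. The main theorem rests on the next two statements.

**1.4 Theorem.** *There is a $D_0=D_0(\varepsilon)$ such that:*

*(a) every admissible $\mu$ hosts every $\lambda\vdash|\mu|$ with $D(\lambda)\ge D_0$;*

*(b) every sufficiently large admissible $\mu$ hosts every nonexceptional $\lambda\vdash|\mu|$ with $D(\lambda)<D_0$.*

**1.5 Proposition.** *If $\mu=\mu^t$ is not a square and $D(\mu)\ge6$, then $\mu$ hosts every exceptional $\lambda\vdash|\mu|$.*

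Theorem 1.4 is proved in Section 5 and Proposition 1.5 in Section 3.

*Proof of Theorem 1.1.* Theorem 1.4 covers all nonexceptional $\lambda$. Since $D(\mu)\ge N/(2\mu_1)$ is large, Proposition 1.5 covers exceptional $\lambda$ when $\mu$ is not a square. A square hosts no exceptional $\lambda$, by the last fact above and transposition. ∎

### 1.2 Consequences and related work

Theorem 1.1 settles the following in all sufficiently large degrees.

* Pak, Panova and Vallejo conjectured that chopped squares $(k^{k-1},k-1)$ and caret shapes are universal [PPV16, Conj. 3.1, 3.2]. Both families have $\mu_1=O(\sqrt N)$.
* Bessenrodt and Panova conjectured that every nonsquare self-conjugate $\mu\vdash N$ with $D(\mu)$ above some threshold is universal [Pan23, §5]. The threshold $\sqrt N-N^{1/4-\varepsilon}$ works.
* The list of types missing for a square is the one conjectured by Zhao [Zha23].

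Our $N_0$ comes from a compactness argument and is not explicit, so small degrees remain open. Unlike [Ope26a], we obtain Saxl's conjecture only for large staircases.

The plan of distributing the columns of $\lambda$ among pieces of $\mu$ comes from [IP17]. Luo and Sellke [LS17] used the semigroup property in a similar way for staircases. Section 2 builds on the character formula of Stanley, Féray and Śniady [FŚ11] and on Biane's idea that characters approximately factorize [Bia98]. Passing from a zero-free region to cumulant bounds is standard in statistical mechanics. Slonim [Slo26] has applied character estimates for balanced diagrams to Kronecker coefficients of large degree.

### 1.3 Consequences for geometric complexity theory

Let $q^m_\lambda(d[n])$ be the multiplicity of $\lambda\vdash nd$ in the coordinate ring of the $\mathrm{GL}_{n^2}$-orbit closure of $X_{1,1}^{n-m}\mathrm{per}_m$. If $q^m_\lambda(d[n])>0=g(\lambda,n\times d,n\times d)$, then the determinantal complexity of $\mathrm{per}_m$ exceeds $n$. By [IP17] no such $\lambda$ exists for $n>3m^4$. See [BIP19] for the analogue for the orbit closure of the determinant. In Section 6 we make the range linear.

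**1.6 Corollary.** *Let $m$ be large and $n\ge16m$. If $g(\lambda,n\times d,n\times d)=0$, then $q^m_\lambda(d[n])=0$.*

## 2 Proof of positivity for narrow triples

Let $\chi^\lambda$ be the character of $[\lambda]$, let $f^\lambda$ be its degree, and let $(N)_s=N(N-1)\cdots(N-s+1)$. Let $\mathcal D_s\subseteq\mathfrak S_s$ be the set of permutations without fixed points. For $\sigma\in\mathfrak S_s$ put $\Sigma^\lambda(\sigma):=(N)_s\chi^\lambda(\sigma)/f^\lambda$, which is $0$ for $s>N$. Let $t^\sigma$ be the product of variables $t_k$, one for each cycle of $\sigma$ of length $k\ge2$. Define
$$F_\lambda(t):=\frac{N!}{f^\lambda}\,s_\lambda\big|_{p_1=1,\ p_k=t_k}=\sum_{\sigma\in\mathfrak S_N}\frac{\chi^\lambda(\sigma)}{f^\lambda}t^\sigma=\sum_{s\ge0}\frac1{s!}\sum_{\sigma\in\mathcal D_s}\Sigma^\lambda(\sigma)t^\sigma,$$
where $s_\lambda$ is the Schur function, written in the power sums $p_k$.

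### 2.1 A zero-free polydisc

By [FŚ11, Thm. 2], for $s\le N$,
$$\Sigma^\lambda(\sigma)=\sum_{\sigma_1\sigma_2=\sigma}\operatorname{sgn}(\sigma_1)\,\mathrm{Col}^\lambda(\sigma_1,\sigma_2).$$
Here $\mathrm{Col}^\lambda$ counts the assignments of a column to each cycle of $\sigma_1$ and a row to each cycle of $\sigma_2$ such that every point of $\{1,\dots,s\}$ receives a box of $\lambda$. The summand is multiplicative over the orbits of $\langle\sigma_1,\sigma_2\rangle$. Hence the terms of $\log F_\lambda$ with $s\le N$ are given by the same sum, restricted to transitive pairs.

A transitive pair is a bipartite map with $s$ edges. If it has genus $h$ and $\sigma$ has $r$ cycles, then $\sigma_1$ and $\sigma_2$ together have $s-r+2-2h\ge2$ cycles.

**2.1 Lemma.** *There are at most $(s-1)!\,45^ss^{2h}$ transitive pairs in $\mathfrak S_s$ of genus $h$.*

*Proof.* Each rooted bipartite map corresponds to $(s-1)!$ pairs. Walk around a spanning tree from the root. Record for each half-edge whether it opens a tree edge, closes a tree edge, or lies outside the tree. There are at most $9^s$ such words.

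Contracting the tree leaves a one-vertex map of genus $h$ with $m\le s$ edges. This map and the word determine the original map. The number $e_h(m)$ of rooted one-vertex maps satisfies
$$(m+1)e_h(m)=(4m-2)e_h(m-1)+(m-1)(2m-1)(2m-3)e_{h-1}(m-2)$$
by [HZ86]. Induction gives $e_h(m)\le5^mm^{2h}$. ∎

**2.2 Proposition.** *Fix $\delta>0$ and let $N$ be large. Let $\lambda\vdash N$ with $x:=\|\lambda\|\le N^{1-\delta}$. If $|t_k|\le(xN^\delta)^{1-k}$ for all $k\ge2$, then $F_\lambda(t)\ne0$.*

*Proof.* Specialize $p_1=1$ and $p_k=\theta^{k-1}t_k$, where $\theta$ is a variable. Write $\lambda=(a_1,\dots,a_D\,|\,b_1,\dots,b_D)$ in Frobenius notation. Giambelli's formula gives $s_\lambda=\det K(\theta)$, where $K_{ij}=s_{(a_i|b_j)}$. We construct an approximate inverse of $K(1)$.

Each entry of $K(\theta)$ is a polynomial of degree less than $2x$. The absolute values of its coefficients sum to at most $1$, because $|t_k|\le1$ and an irreducible character has mean absolute value at most $1$.

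Expand $K(\theta)^{-1}=\sum_nG_n\theta^n$. Its entries are $\pm s_{\lambda'}/s_\lambda$, where $\lambda'\subseteq\lambda$ arises by deleting one $a_i$ and one $b_j$. Thus $|\lambda|-|\lambda'|\le2x$. Each entry is $F_{\lambda'}/F_\lambda$ times a constant of absolute value at most $N^{2x}$.

Put $M=\lceil2x+10x/\delta\rceil$ and let $1\le n\le M$. The coefficient of $\theta^n$ in $\log(F_{\lambda'}/F_\lambda)$ is a sum over transitive pairs with $s-r=n$. These have $s\le2n\le|\lambda'|$ and $2h\le n$. An assignment that is counted for $\lambda$ but not for $\lambda'$ sends some point into $\lambda\setminus\lambda'$. Hence
$$0\le \mathrm{Col}^\lambda-\mathrm{Col}^{\lambda'}\le s\cdot2x\cdot x^{n-2h}.$$
By Lemma 2.1 the coefficient has absolute value at most
$$\sum_{s\le2n}\ \sum_{h\le n/2}2x\,45^s(s/x)^{2h}N^{-\delta n}\le x\,(C_\delta N^{-\delta})^n\le x\,2^{-n}N^{-\delta n/2}.$$
Exponentiate this majorant and evaluate it at $\theta=N^{\delta/2}$. This shows that for $n\le M$ the coefficient of $\theta^n$ in $F_{\lambda'}/F_\lambda$ has absolute value at most $e^xN^{-\delta n/2}$. So the entries of $G_n$ are bounded by $N^{3x-\delta n/2}$.

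In $K(\theta)\sum_{n\le M}G_n\theta^n-I$ only terms with $n>M-2x$ survive. At $\theta=1$ its entries are therefore bounded by $2x^2N^{3x-5x}<1/D$. Hence $K(1)$ is invertible. ∎

### 2.2 Cumulants

*Proof of Theorem 1.3.* Since $\|\lambda^i\|\ge\sqrt N$, each $\|\lambda^i\|$ is at most $N^{1-\varepsilon}$. Apply Proposition 2.2 with $\delta=\varepsilon/6$ and put $y_i=\|\lambda^i\|N^\delta$. Then $y_1y_2y_3\le N^{2-\varepsilon/2}$.

Define $\kappa_i$ by
$$\log F_{\lambda^i}=\sum_s\frac1{s!}\sum_{\sigma\in\mathcal D_s}\kappa_i(\sigma)t^\sigma .$$
Then $\Sigma^{\lambda^i}(\sigma)$ is the sum, over all set partitions of the cycles of $\sigma$, of the product of $\kappa_i$ over the blocks.

On the polydisc of Proposition 2.2, the function $\log F_{\lambda^i}$ is holomorphic, vanishes at $0$, and has real part at most $\log N!$. Put $\Lambda=2N\log N$. Carathéodory's coefficient inequality bounds the coefficient of $t^\sigma$ by $\Lambda y_i^{s-r}$. If $\sigma\in\mathcal D_s$ has cycle lengths $\rho_1,\dots,\rho_r$, its centralizer has order at most $r!\prod\rho_j$. Hence
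$$|\kappa_i(\sigma)|\le\Lambda\,r!\,\rho_1\cdots\rho_r\;y_i^{s-r}.\tag{2.3}$$

Now let
$$G(z)=\sum_sG_sz^s:=\sum_s\frac{z^s}{s!}\sum_{\sigma\in\mathcal D_s}\prod_{i=1}^3\Sigma^{\lambda^i}(\sigma),\qquad \log G(z)=\sum_{s\ge2}W_sz^s .$$
By the exponential formula, $s!\,W_s$ is a sum of products of the $\kappa_i$. It runs over $\sigma\in\mathcal D_s$ and over triples of set partitions of the cycles of $\sigma$ whose join has one block.

Fix $s\le N$ and $\sigma$ with $r$ cycles. Such a triple has $c\le2r+1$ blocks in total. Use $|B|!\le2^{|B|}(|B|-1)!$ and interpret $(|B|-1)!$ as a choice of cyclic order on the block $B$. Since $r\le\Lambda$,
$$\sum_{\text{triples}}\Lambda^c\prod_B|B|!\le8^r\Big(\frac\Lambda r\Big)^{2r+1}\Big(\sum_{\pi\in\mathfrak S_r}r^{\#\text{cycles}(\pi)}\Big)^3\le(64e)^r\,r!\,\Lambda^{2r+1}.$$
We have $r\le s/2$ and $\prod\rho_j\le2^s$, and there are at most $2^s$ compositions of $s$. So (2.3) gives
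$$|W_s|\le C^s\Lambda\max_{r\le s/2}\Lambda^{2r}(y_1y_2y_3)^{s-r}\le\Lambda\,(C\Lambda N^{1-\varepsilon/4})^s .$$
For large $N$ it follows that $\sum_{s\le N}|W_s|(200/N^2)^s\le\omega:=N^{1-\varepsilon/3}$.

The polynomial $G$ is the truncation at degree $N$ of $\exp(\sum_{s\le N}W_sz^s)$, and the $W_s$ are real. Therefore
$$|G_s|\le e^\omega(N^2/200)^s,\qquad G(z)\ge e^{-\omega}-2^{-N}e^{\omega}\quad\text{for }0<z\le100/N^2.\tag{2.4}$$

Let $U,V$ be independent random variables with density $u^Ne^{-u}/N!$ on $(0,\infty)$. Then $\mathbb E\,U^{-s}=1/(N)_s$ for $s\le N$. Sorting permutations by their support gives
$$\frac{N!\,g(\lambda^1,\lambda^2,\lambda^3)}{f^{\lambda^1}f^{\lambda^2}f^{\lambda^3}}=\sum_{s\le N}\frac{G_s}{(N)_s^2}=\mathbb E\,G\Big(\frac1{UV}\Big).$$
We have $\mathbb E[U^{-s};U<N/10]\le(e/10)^N(10/N)^s$ and $\mathbb E\,V^{-s}\le(10/N)^s$. By (2.4), the event $\min(U,V)<N/10$ contributes at most $4(e/10)^Ne^\omega$ in absolute value. Its complement has probability at least $1/2$, and there the lower bound in (2.4) applies. The expectation is thus at least $\frac12e^{-\omega}-5\cdot2^{-N}e^\omega>0$. ∎

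## 3 Kronecker positivity via highest weight vectors

Fix $\ell$ and $R\ge\ell(\alpha)$. Consider polynomials in the entries of $R\times R$ matrices $A_1,\dots,A_\ell$. Let $H_\alpha$ be the space of highest weight vectors of weight $(\alpha,\alpha)$ for left and right multiplication by $\mathrm{GL}_R$. It is a $\mathrm{GL}_\ell$-module in which each $\lambda$ with $\ell(\lambda)\le\ell$ has multiplicity $g(\lambda,\alpha,\alpha)$.

### 3.1 Decoupling short columns

The first lemma strengthens the semigroup property when the two summands have columns of very different lengths.

**3.1 Lemma** (Decoupling). *Let all columns of $\beta$ have length at most $j$, and let all columns of $\gamma$ have length at least $a>\ell j$. Suppose that $\beta$ hosts $\kappa$ and $\gamma$ hosts $\nu'$. If $\ell(\nu)\le\ell$ and the Littlewood–Richardson coefficient $c^\nu_{\kappa\nu'}$ is positive, then $\beta+\gamma$ hosts $\nu$.*

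*Proof.* It suffices to show that the multiplication map $H_\beta\otimes H_\gamma\to H_{\beta+\gamma}$ is injective. Elements of $H_\beta$ depend only on the leading $j\times j$ blocks of the $A_i$. Elements of $H_\gamma$ are invariant under $\mathrm{SL}_a$ acting on the first $a$ rows, since $\gamma_1=\dots=\gamma_a$.

For generic $A$, the leading $a\times j$ blocks of the $A_i$, placed side by side, have rank $\ell j$. So the leading $j\times j$ blocks of the $gA_i$, for $g\in\mathrm{SL}_a$, form a dense set of $\ell$-tuples.

Suppose $\sum_sp_sf_s=0$ with $f_s\in H_\gamma$ and linearly independent $p_s\in H_\beta$. For generic $A$, the polynomial $\sum_sf_s(A)p_s$ vanishes on this dense set. Hence all $f_s(A)$ vanish. ∎

### 3.2 Partitions of bounded length

**3.2 Proposition.** *For all $\ell,K$ there is a $t_0$ such that for all $R\ge t\ge t_0$ the following holds. If $\ell(\alpha)\le R$, $\alpha_t\ge\alpha_1/K$, and $\alpha_1$ is sufficiently large, then $\alpha$ hosts every $\lambda\vdash|\alpha|$ with $\ell(\lambda)\le\ell$ and $\bar\lambda\notin\mathscr X$.*

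*Proof.* Choose $t_0>\max(2K\ell,\ \ell+4,\ 3\max(\ell,9)^{3/2})$. Suppose there is a sequence of counterexamples with $\alpha_1\to\infty$. Pass to a subsequence along which the number of columns of each given length, in $\alpha$ and in $\lambda$, is constant or tends to infinity.

If only the length $1$ is unbounded in $\lambda$, then $\bar\lambda$ is constant. Cut the rectangle $t\times\alpha_t$ out of $\alpha$ and apply the rectangle theorem of [IP17]. The remaining pieces host single rows, so $\alpha$ hosts $\lambda$. We may therefore assume that some length $c\ge2$ is unbounded in $\lambda$.

*Step 1: diagonal matrices.* The leading $j\times j$ minors of the matrices $\sum u_iA_i$ lie in $H_{(1^j)}$. Restrict to diagonal matrices, whose diagonal entries form vectors $x_1,\dots,x_R\in V=\mathbb C^\ell$. The minors become $\prod_{i\le j}\langle u,x_i\rangle$. Let $M_\alpha$ be the span of the products of such polynomials, with one factor for each column of $\alpha$. Then $\alpha$ hosts every type that occurs in $M_\alpha$.

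Let $J$ be the set of column lengths that are unbounded in $\alpha$, and let $k=\max J\ge t$. Write $\alpha=\beta+\gamma$, where $\gamma$ consists of the columns with lengths in $J$. Then $\beta$ is constant. Let $S\le\mathfrak S_k$ be the Young subgroup whose blocks end at the elements of $J$. The map
$$\mathbb P(V)^k/S\longrightarrow\prod_{j\in J}\mathbb P(\mathrm{Sym}^jV),\qquad x\mapsto(x_1\cdots x_j)_{j\in J},$$
is a closed embedding. Indeed, the Chow map of each block is a closed embedding [GKZ94, Ch. 4], and so is $(f,g)\mapsto(f,fg)$. By Serre vanishing, late in the sequence $M_\gamma$ consists of all $S$-invariant polynomials of multidegree $\gamma$.

*Step 2: two auxiliary polynomials.* A *bracket* is the determinant of the first $c$ coordinates of $c$ vectors. Fix a generic point $x^\circ\in V^R$ and project its first $k$ vectors to $\mathbb P^{c-1}$.

No nontrivial permutation of this configuration is projectively equivalent to it. To see this, note that the permutations with this property at a generic point form a normal subgroup of $\mathfrak S_k$. Since $k\ge c+4$, it does not contain the $3$-cycle on the last three points, which fixes a projective frame. So the subgroup is trivial.

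Cross-ratios separate the inequivalent configurations. Hence there is a multihomogeneous polynomial $Q(x_1,\dots,x_k)$ in brackets with $Q(x^\circ)\ne0$ and $Q(\sigma x^\circ)=0$ for all $1\ne\sigma\in\mathfrak S_k$.

Next let $w_i(y)$ be the bracket of $x_1,\dots,x_c$ with $x_i$ replaced by $y$. Put
$$Z_x(y)=\sum_{i=1}^cz_i\,w_i(y)\prod_{i'\ne i}w_{i'}(x_{c+1}).$$
This is linear in $y$ and multihomogeneous in $x$. For generic constants $z_i$ we have $Z_{x^\circ}(x^\circ_i)\ne0$ for all $i\le R$.

*Step 3: the highest weight vector.* With a second set of vectors $x'_i$, put
$$P(x',x)=B(x)\,Q(x)\prod_{i\le R}Z_x(x_i')^{\beta_i}.$$
Here $B$ is a product of top-justified minors of $(x_1,\dots,x_k)$. We choose it so that $P$ has weight $\lambda$ and has multidegree $\gamma$ in $x$.

Such a $B$ exists. The other factors have bounded multidegree and use a bounded number of columns of length $c$. Let $\lambda'$ consist of the remaining columns of $\lambda$. The remaining multidegree is nonnegative and has sum $|\lambda'|$. Its entries are at most $\alpha_1\le|\lambda'|/\ell$, because $|\lambda|\ge t\alpha_1/K\ge2\ell\alpha_1$. So it is dominated by $\lambda'$, and the Gale–Ryser theorem provides minors with distinct columns. They are nonzero at $x^\circ$.

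Now $\sum_{\sigma\in S}P(x,\sigma x)$ lies in $M_\beta M_\gamma=M_\alpha$. It is a highest weight vector of weight $\lambda$. Its value at $x^\circ$ is $P(x^\circ,x^\circ)\ne0$, a contradiction. ∎

To match sizes exactly we use the Erdős–Ginzburg–Ziv theorem [EGZ61]. It implies that if $\tau\mid t$, then among any $t+\tau$ integers there are $t$ with sum divisible by $\tau$. We call such a selection *zero-sum*.

**3.3 Lemma.** *Let $\tau\mid t$ and $a\ge2t$. Let $\alpha$ have at most $Ka$ rows, at least $a$ of them marked. Then the rows can be split into classes, each with at least $t$ marked rows and at most $6Kt$ rows, such that all classes but at most one have size divisible by $\tau$.*

*Proof.* Start $p=\lfloor a/2t\rfloor\ge a/4t$ classes with disjoint zero-sum sets of $t$ marked rows. Split the other rows into zero-sum sets of at most $\tau$ rows and one remainder of fewer than $\tau$ rows. Add each set to a class that currently has the fewest rows. Each class gains at most $Ka/p+\tau$ rows. ∎

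For a given $\ell$ put $\tau=14\cdot\ell!$. A *bundle* is a rectangle with $\tau$ boxes and at most $\ell$ rows. A bundle with at least two rows has at least $7$ boxes below its first row. So $\bar\nu\notin\mathscr X$ for every sum $\nu$ of bundles.

**3.4 Corollary.** *Fix $\ell$. If $\|\alpha\|\le200D(\alpha)$ and $D(\alpha)$ is large, then $\alpha$ hosts every $\lambda\vdash|\alpha|$ with $\ell(\lambda)\le\ell$ and $\bar\lambda\notin\mathscr X$.*

*Proof.* Mark the first $D(\alpha)$ rows and apply Lemma 3.3, with $t$ a fixed large multiple of $\tau$. Proposition 3.2 applies to each class.

Group the columns of $\lambda$ into bundles, leaving boundedly many over. Pick a class so that all other classes have size divisible by $\tau$. Give it the leftover columns and one bundle of each height that occurs. Then fill all classes with the remaining bundles. Each class receives a partition $\nu$ with $\bar\nu\notin\mathscr X$. ∎

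### 3.3 The exceptional partitions

*Proof of Proposition 1.5.* If all rows of length at least $D(\mu)$ were equal, then $\mu$ would be a square. So we can choose four such rows, not all equal. Choose the first six columns and one column that meets exactly $j$ of these rows, where $0<j<4$. This gives the subdiagram $\alpha=(4\times6)+(1^j)$. By cutting and transposition it suffices to show that, for each $\rho\in\mathscr X$, $\alpha$ hosts the partition $\lambda$ with $\bar\lambda=\rho$.

Take $4\times4$ matrices $A_0,A_1,\dots$ and put $X_i=A_iA_0^{-1}$. For $\rho=(1),(1^2),(1^4),(1^6),(2,1),(3,1)$ let $P$ be, respectively,
$$X_1-\tfrac14\operatorname{tr}X_1,\quad \mathrm{St}_2,\quad \mathrm{St}_4,\quad \mathrm{St}_6,\quad[X_1,[X_1,X_2]],\quad[X_1,[X_1,[X_1,X_2]]].$$
Here $\mathrm{St}_k=\sum_\pi\operatorname{sgn}(\pi)X_{\pi(1)}\cdots X_{\pi(k)}$. Each $P$ is unchanged if we add to $X_i$ a scalar or a multiple of some $X_{i'}$ with $i'<i$.

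Multiply $\det(A_0)^6$ by the coefficient of $z$ in the leading $j\times j$ minor of $A_0+zPA_0$. The result is a polynomial, and it is a highest weight vector of weight $(\lambda,\alpha,\alpha)$.

At $A_0=I$ its value is the trace of the leading $j\times j$ block of $P$. Each $P$ takes a nonzero traceless value; for $\mathrm{St}_k$, recall that $4\times4$ matrices satisfy no identity of degree below $8$. The conjugates of that value span $\mathfrak{sl}_4$. So one of them has nonzero block trace. ∎

## 4 Removing rings

Let $\mu=\mu^t\vdash N$ and $D=D(\mu)$. We call the indices $i\le D$ *inner* and the indices $D<i\le\mu_1$ *outer*.

For a set $I$ of indices, let $\mu^I$ be the self-conjugate diagram obtained by deleting the columns in $I$ and then the rows in $I$. The deleted boxes form the *ring* of $I$. It consists of two *strips*. The first is made of the columns in $I$. The second, after transposition, is made of these columns with the rows in $I$ deleted.

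We fill rings with *packets*, which are partitions of a common size $\tau$. Put $u=\lceil2/\varepsilon\rceil$ and let $\tau_0$ be large in terms of $\varepsilon$. There are two settings.

* **Long packets.** Here $\tau_0\le\tau\le N^{1/2-\varepsilon/3}$. All packets have the same number $u'\le u$ of columns, each of length at least $\tau/2u$. Put $t=\tau$ and $h=\tau^{2/3}$.
* **Bundles**, for a fixed $\ell$. Let $t$ be a multiple of $\tau$, and let $h$ be a constant, so large that the transpose of Proposition 3.2 applies in Lemma 4.1 below.

Constants $C$ may depend on $\varepsilon$ and $\ell$, and $N$ is large in terms of them.

A diagram *accepts* the packets if its size is divisible by $\tau$ and it hosts every sum of packets of that size. A ring accepts them if both strips do. In that case, if $\nu$ is a sum of packets of the size of the ring and $\mu^I$ hosts $\lambda'$, then $\mu$ hosts $\lambda'+\nu$.

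**4.1 Lemma.** *Let $a\ge h$. Suppose that $\alpha$ has at most $300t$ columns and at most $300a$ rows, that at least $a$ rows have length at least $t$, and that $\tau$ divides $|\alpha|$. Then $\alpha$ accepts the packets.*

*Proof.* For bundles this is Proposition 3.2 for $\alpha^t$. For long packets, Lemma 3.3 reduces the claim to diagrams with $\|\alpha\|\le1800\tau$ and $|\alpha|\ge\tau^{5/3}$. A sum $\nu$ of packets of that size has $\|\nu\|\le C\tau$. So $\|\alpha\|^2\|\nu\|\le C\tau^3\le|\alpha|^{1.9}$, and Theorem 1.3 applies. ∎

Call $\mu$ *fat* if $\mu_1\le100D$.

**4.2 Lemma** (Fat diagrams). *Let $\mu$ be fat and let $P$ be an interval of at most $D/2$ inner indices. There is a set $I$, disjoint from $P$, with $|I|\le101t$, whose ring accepts the packets. The diagram $\mu^I$ is fat, $D(\mu^I)=D-t$, and the ring has at most $20200\,tD$ boxes.*

*Proof.* Since $D\ge\sqrt N/100$, we have $D\ge1000t$. Choose two disjoint intervals of $2t$ inner indices outside $P$. For one of them, at least half of the outer columns have their length outside the interval. Each of these columns meets all rows of the interval or none. Let $I_1$ be a zero-sum set of $t$ columns from this interval.

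If $\mu_1\le100(D-t)$, put $I_2=\emptyset$. Otherwise there are more than $400t$ outer columns. Then let $I_2$ be a zero-sum set of $100t$ outer columns of the kind just described.

Put $I=I_1\cup I_2$. The number of boxes with both indices in $I$ is divisible by $t$. So both strips have size divisible by $\tau$, and Lemma 4.1 applies with $a=D-t$. The other claims follow by counting rows and columns. ∎

**4.3 Lemma** (Diagrams with long arms). *Let $\mu$ be admissible and not fat. There is a nonempty set $I$ whose ring accepts the packets, has at most $Ct\sqrt N$ boxes, and satisfies*
$$\frac{(\mu^I)_1}{|\mu^I|^{4/5}}\le\frac{\mu_1}{N^{4/5}}.\tag{4.4}$$
*In particular, $\mu^I$ is admissible.*

*Proof.* Put $T=N/\mu_1$. From admissibility and $N\le2D\mu_1$ we get $N^{1/4+\varepsilon}\le T\le\sqrt N/7$. We will choose $I$ so that
$$\sum_{i\in I}\mu_i\le0.6\,T|I|\qquad\text{and}\qquad|I|\le Ct\sqrt N/T.\tag{4.5}$$
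This gives the bound on the size of the ring. Moreover $z:=|I|/\mu_1=o(1)$, $(\mu^I)_1\le(1-z)\mu_1$, and $|\mu^I|\ge(1-1.2z)N$. These imply (4.4).

There are at least $0.99\mu_1$ outer columns, and they contain at most $N/2$ boxes. So at least $0.08\mu_1$ of them have length at most $0.55T$.

*Case 1: at least half of these columns have length at least $h$.* Then $2t$ of them have lengths within a factor $2$ of each other. Let $I$ be a zero-sum set of $t$ of these. The two strips coincide, and Lemma 4.1 applies.

In the remaining cases at least $0.04\mu_1$ outer columns have length less than $h$ and at most $0.55T$. Call them *thin*. We combine them with longer columns, chosen as follows.

The columns with index greater than $\sqrt N/4$ have length at most $4\sqrt N$. By symmetry they contain at least $N/3$ boxes. Those shorter than $T/6$ contain at most $N/6$ boxes. So for some $a\in[T/6,4\sqrt N]$, at least $\sqrt N/(C\log N)\ge2t$ of them have lengths in $[a,2a)$ and are all inner or all outer. Let $I_1$ be a zero-sum set of $t$ of these.

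We take $I=I_1\cup I_2$, where $I_2$ is a zero-sum set of $w$ further thin columns, with
$$40at/T\le w\le40at/T+Ct.$$
Then (4.5) holds. No thin column meets a row in $I$. So each strip has the form $\beta+\gamma$, where $\beta$ consists of the columns in $I_2$, and $\gamma$ has $t$ columns with lengths in $[a/2,2a]$. Both $|\beta|$ and $|\gamma|$ are divisible by $\tau$. In Cases 2 and 3 take for $w$ the least possible multiple of $\tau$. There are enough thin columns, since $w+2t=o(\mu_1)$.

*Case 2: bundles.* Let $\nu$ be a sum of bundles of size $|\beta|+|\gamma|$. We have $|\beta|\le hw=o(|\nu|)$. Remove a horizontal strip of $|\beta|$ boxes from $\nu$ to obtain $\nu'$ with $\overline{\nu'}\notin\mathscr X$, as follows.

If at least half of the boxes of $\nu$ lie in columns of length $1$, shorten the first row. Otherwise $|\bar\nu|\ge|\nu|/4$, and any horizontal strip will do. One exists because $\nu_1\ge|\nu|/\ell$.

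By Proposition 3.2, $\gamma$ hosts $\nu'$. Also $\beta$ hosts the single row. By Lemma 3.1 and Pieri's rule, $\beta+\gamma$ hosts $\nu$.

*Case 3: long packets and $a\le\tau^{2-\varepsilon}$.* A strip has $n$ boxes, where $\tau a/2\le n\le C\tau a$. It has at most $4a$ rows and at most $C\tau a/T$ columns. A sum $\nu$ of packets of size $n$ has $\|\nu\|\le C\max(\tau,a)$. So the product in Theorem 1.3 is at most
$$Cn^2\max(\tau,a)\max(\tau^{-2},T^{-2}).$$
Now $\max(\tau,a)\le4\sqrt N\le4T^2N^{-2\varepsilon}$. Also $\max(\tau,a)\le\tau^{2-\varepsilon}$ and $\tau\ge\sqrt a\ge N^{1/8}$. The product is therefore at most $n^{2-\varepsilon/10}$, and Theorem 1.3 applies.

*Case 4: long packets and $a>\tau^{2-\varepsilon}$.* Then $\tau\le N^{1/4+\varepsilon/2}=o(T)$ and $\tau=o(a)$.

By Theorem 1.3 and cutting, there is an absolute constant $j_0$ such that $j\times w$ hosts itself whenever $w\ge j\ge j_0$. By square positivity, $j\times w$ also hosts itself whenever $j\mid w$.

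Let $k$ be the least multiple of $j_0!$ with $u'k\ge40a/T$, and put $w=u'\tau k$. Then
$$\frac{wh}{\mu_1}\le\frac{40a\tau^{5/3}}N+\frac{C\tau^{5/3}}{\sqrt N}=o(1).$$
So we can choose $I_2$ to consist of $w$ thin columns of one length $j<\tau^{2/3}$. Thus $\beta=j\times w$ hosts itself.

Let $\nu$ be a sum of packets of size $|\beta|+|\gamma|$. Write $\nu=\nu^1+\nu^2$, where $\nu^1$ consists of $\tau k$ packets and therefore has $w$ columns. Shorten each column of $\nu^1$ by $j$ boxes to obtain $\tilde\nu^1$. The shortened packets have size $\tau'=\tau-u'j\ge\tau/2$.

Since $\tau'k=o(a)$, we can cut $k$ rectangles $\tau'\times\tau$ from the full rows of $\gamma$. By Theorem 1.3, each of them hosts any sum of $\tau$ shortened packets. The remaining rows of $\gamma$ host $\nu^2$, by Lemma 4.1. So $\gamma$ hosts $\tilde\nu^1+\nu^2$.

The partition $\nu^1$ is the union of the rows of $\beta$ and of $\tilde\nu^1$, so $c^{\nu^1}_{\beta,\tilde\nu^1}>0$. The Littlewood–Richardson semigroup property gives $c^{\nu}_{\beta,\,\tilde\nu^1+\nu^2}>0$. Finally, $\ell(\nu)\le\tau$ and $a/2>\tau j$. By Lemma 3.1, $\beta+\gamma$ hosts $\nu$. ∎

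## 5 Proof of Kronecker positivity

The *arm* of $\lambda$ consists of the columns to the right of its Durfee square. The *leg* consists of the rows below that square. Deleting arm columns or leg rows does not change $D(\lambda)$. Since $\mu$ is self-conjugate, we may fill a ring with arm columns or, after transposing $\lambda$, with leg rows.

### 5.1 Large Durfee size

*Proof of Theorem 1.4(a).* We use induction on $N$. Since $N\ge D_0^2$, we may choose $D_0$ so that $N$ is as large as needed below.

If $\|\lambda\|\le N^{1/2+\varepsilon}$, then $\|\lambda\|\|\mu\|^2\le N^{2-\varepsilon}$ and Theorem 1.3 applies. Otherwise we may assume that $\lambda_1>N^{1/2+\varepsilon}$.

At most $N^{1/2+\varepsilon/2}$ columns of $\lambda$ are longer than $N^{1/2-\varepsilon/2}$. So for some $c\le N^{1/2-\varepsilon/2}$, at least $n:=\lceil N^{1/2+0.9\varepsilon}\rceil$ arm columns have lengths in $[c,2c)$. From these we form $p=\lceil N^{1/2+\varepsilon/2}\rceil$ disjoint packets.

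If $c<\tau_0$, form bundles with $\ell=2\tau_0$. If $c\ge\tau_0$, we use the sunflower argument of Erdős and Sárközy [ES92]. At least $\binom nu/(2uc)>u!\,p^u$ of the $u$-element sets of these columns have the same total length. By the Erdős–Rado lemma [ER60], $p$ of these sets form a sunflower. Its petals are disjoint and nonempty. They have the same number of columns and the same number of boxes, so they are long packets.

Lemma 4.2 or Lemma 4.3 gives a ring that accepts the packets and needs at most $C\sqrt N\le p$ of them. Delete these packets from $\lambda$ to obtain $\lambda'$, so that $D(\lambda')=D(\lambda)$. The diagram $\mu^I$ is admissible; in the fat case this holds because its size is at least $D_0^2$. By induction $\mu^I$ hosts $\lambda'$. Hence $\mu$ hosts $\lambda$. ∎

### 5.2 Bounded Durfee size

Here the induction could end at a small diagram, about which we know nothing. We therefore remove the leg while $\mu$ is still large.

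*Proof of Theorem 1.4(b).* Suppose there is a sequence of counterexamples with $N\to\infty$. Put $\ell=D_0$. Group the arm columns of $\lambda$ into bundles, and do the same with the leg rows. Set aside one bundle of each kind that occurs, and call the other bundles *free*.

Only $O(1)$ boxes lie outside the free bundles. Deleting free bundles leaves $\lambda$ nonexceptional. If we remove an accepting ring from $\mu$ and free bundles of the same total size from the arm or from the leg, we again have a counterexample. Below, $\lambda$, $\mu$ and $D=D(\mu)$ always refer to the current pair.

*Step 1: making $\mu$ fat.* While $\mu$ is not fat, remove a ring given by Lemma 4.3. Fill it from the arm or the leg, whichever has more free bundles. By (4.4), the current size $N'$ satisfies
$$\sqrt{N'}\le\mu_1\le N^{-1/20}N'^{\,4/5}.$$
So $N'\ge N^{1/6}$ throughout, and the process ends at a fat diagram whose size tends to infinity.

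Let $y$ be the number of boxes in free leg bundles. After transposing, we may assume that the arm has at least as many free bundles as the leg. If $y$ is bounded along a subsequence, then so is $\ell(\lambda)$, contradicting Corollary 3.4. So $y\to\infty$.

*Step 2: reserving a last ring.* Put $t^*=20200\,t$. Since $\mu_1\le100D$, there is an interval $P$ of $2t^*$ inner indices whose column lengths differ by at most $400t^*$. Deleting other indices does not increase these differences.

Let $f$ be $2t^*$ times the current length of the first column of $P$. Then $2t^*D\le f\le200t^*D$. The rings in Steps 3 and 4 come from Lemma 4.2 and avoid $P$. Each has at most $f/2$ boxes and lowers $f$ by $O(1)$.

*Step 3: shortening the leg.* While $y\ge f$, remove a ring and fill it from the leg. The arm is untouched, so $D$ still tends to infinity. Each such step leaves $y\ge f/2$, with $f$ taken before the step. We thus reach $y<f$ with $y\to\infty$.

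*Step 4: matching the sizes.* While $y<f$, remove a ring and fill it from the arm. At each such step $D>y/(200t^*)\to\infty$. There are $D^2-O(D)$ boxes in free arm bundles, so the step is possible. Since $D$ decreases, the process stops. At that point $f\le y\le f+O(1)$.

*Step 5: removing the leg.* Let $I\subseteq P$ be a zero-sum set of $t^*$ columns. By Proposition 3.2, its ring accepts bundles. The ring has between $f-O(1)$ and $f$ boxes. Fill it from the leg.

Now $y=O(1)$, so $\ell(\lambda)$ is bounded. Moreover $\mu_1\le200D$ and $D\to\infty$. This contradicts Corollary 3.4. ∎

## 6 Proof of the bound in geometric complexity theory

*Proof of Corollary 1.6.* Suppose that $q^m_\lambda(d[n])>0$. Then $\lambda$ occurs in $\mathrm{Sym}^d(\mathrm{Sym}^nV)$, so $\ell(\lambda)\le d$ and $\bar\lambda\notin\mathscr X$. By [KL14] (see [IP17, §1]), also $\ell(\lambda)\le m^2$ and $|\bar\lambda|\le md\le nd/16$. Let $a_0\ge8$ be such that Theorem 1.1 applies to all squares of side at least $a_0$.

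First suppose that $d<a_0$. For large $n$, the Foulkes–Howe map $\mathrm{Sym}^n(\mathrm{Sym}^d\mathbb C^d)\to\mathrm{Sym}^d(\mathrm{Sym}^n\mathbb C^d)$ is surjective [Bri93]. Its image is the module $M_{d\times n}$ from the proof of Proposition 3.2. So $d\times n$ hosts $\lambda$.

Otherwise put $a=\min(n,d)\ge a_0$ and $b=\max(n,d)$. Then $\ell(\lambda)\le a^2/4$. The columns of $\lambda$ of length at least $2$ contain at most $ab/8$ boxes. Pack them greedily into bins, closing a bin once it has $a^2/4$ boxes. Merge a final unclosed bin with the previous one, if there is one. This gives at most $\max(1,b/2a)\le\lfloor b/a\rfloor$ bins, each with at most $3a^2/4$ boxes.

Fill each bin up to $a^2$ boxes with columns of length $1$. Each resulting partition $\nu$ has $\nu_1\ge8$, and it satisfies $\bar\nu=\bar\lambda$ or $|\bar\nu|\ge7$. So $\nu$ is not exceptional, and $a\times a$ hosts it by Theorem 1.1. The rest of $a\times b$ hosts a single row. Hence $g(\lambda,n\times d,n\times d)>0$. ∎

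## List of notations

| Symbol | Meaning |
|---|---|
| $\alpha$ hosts $\lambda$ | $g(\lambda,\alpha,\alpha)>0$ |
| $\bar\lambda$, $\lambda^t$ | $\lambda$ without its first row; the transpose of $\lambda$ |
| $\lVert\lambda\rVert$ | $\max(\lambda_1,\ell(\lambda))$ |
| $D(\lambda)$ | side of the Durfee square |
| admissible | $\mu=\mu^t\vdash N$ and $\mu_1\le N^{3/4-\varepsilon}$ |
| fat | $\mu_1\le100D(\mu)$ |
| $\mu^I$ | $\mu$ with the rows and columns in $I$ deleted |
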